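\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The instanton singularity of renormalized $\phi^4_4$ theory\\ from flow equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Flow equations show that the coefficients of the renormalized perturbation series of massive Euclidean $\phi^4_4$ theory are finite, and bound their growth from above. Lipatov's semiclassical argument predicts much more: the Borel transform of the series should be singular at the point $-16\pi^2$ determined by the instanton action.

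We prove this prediction for the one-component theory in infinite volume, with the cutoff removed and with all graphs and counterterms included. For every even $n\ge6$, the Borel transform of the $n$-point function at zero momentum continues analytically along $(-16\pi^2,0]$ and is singular at $-16\pi^2$. This point lies beyond the circle through the expected first renormalon. No choice of renormalization scheme makes all the Borel transforms regular on the closed segment.
\end{abstract}

\section{Introduction}

Most quantitative predictions of quantum field theory come from expansions in the coupling constant. Renormalization theory guarantees that each term of such an expansion exists, but it says much less about the series as a whole. Dyson \cite{Dy52} argued that the series must diverge, because the vacuum is unstable when the coupling has the wrong sign. Lipatov \cite{Li} made this quantitative for the interaction $g\phi^4/4!$ in four dimensions. For $g<0$ the massless field equation has solutions of action $16\pi^2/|g|$, the instantons. A formal saddle point calculation then gives a singularity of the Borel transform at $-16\pi^2$. Soon afterwards 't~Hooft \cite{tH} and Parisi \cite{Pa} predicted further singularities, the renormalons, on the positive axis from $32\pi^2/3$ onwards.

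Below four dimensions much of this picture is rigorous. Divergence was proved by Jaffe \cite{Ja} in two dimensions and by de Calan and Rivasseau \cite{CR82} in three. Lipatov's growth rate was established by Spencer \cite{Sp} on a fixed lattice and by Magnen and Rivasseau \cite{MR} for $\phi^4_3$. In these cases the graphs of a given order have a common sign, apart from finitely many types of subtraction. In four dimensions there are subtractions at every order, and cancellations have to be excluded.

The published theorems on large orders in $\phi^4_4$ are upper bounds. De Calan and Rivasseau \cite{CR81} proved that the Borel transform converges near the origin. Magnen, Nicol\`o, Rivasseau and S\'en\'eor \cite{MNRS} bounded the part of the expansion which is free of renormalons with Lipatov's constant. David, Feldman and Rivasseau \cite{DFR} reached the disc bounded by the first renormalon. Keller \cite{Ke} and Kopper \cite{Ko} obtained the local Borel transform from the flow equations of \cite{Po,KKS}. As noted in \cite{Ko}, these results leave open even the divergence of the series; see also the list of problems \cite{Ri}. Recent work on the competition between instantons and renormalons relies on numerical data and formal arguments \cite{KP,BT,Sh}.

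Our starting point is the work of Borji and Kopper \cite{BK}. Using flow equations, they construct the continuum limit $\mathcal L_{l,n}$ of the connected amputated $n$-point function of the lattice theory at each loop order $l$, and prove its Euclidean invariance. They impose BPHZ conditions at zero momentum, and by a theorem of Reisz \cite{Re} the limits are the usual BPHZ coefficients. Here we study the sum over $l$. For mass $m>0$ and even $n\ge6$ write
\begin{equation}\label{series}
m^{n-4}\sum_l\mathcal L_{l,n}(0,\dots,0)=\sum_kc_{n,k}\,g^k,\qquad
B_n(t)=\sum_kc_{n,k}\frac{t^{k-1}}{(k-1)!}.
\end{equation}
(For $n=2,4$ the values at zero momentum are fixed by the renormalization conditions.) Theorems \ref{T1} and \ref{T2} below give the following result.
\begin{quote}\itshape
$B_n$ extends holomorphically to a neighbourhood of $(-16\pi^2,0]$, and to no neighbourhood of $[-16\pi^2,0]$. The same holds for the one-particle irreducible $n$-point function.
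\end{quote}
Thus the first singularity on the negative axis is exactly where Lipatov placed it. In particular $\limsup_k(|c_{n,k}|/k!)^{1/k}\ge1/(16\pi^2)$.

The singularity is obtained by contradiction. We give the regularized theory an expansion with nonnegative coefficients, so that it can be bounded below by selected graphs. Next we differentiate with respect to the mass. This gives a hierarchy of differential inequalities for the $4,6,\dots$-point functions. If $B_n$ were regular at the instanton point, the hierarchy would close at the $n$-point function and give an upper bound on the four-point function. The two bounds conflict when the logarithm of the cutoff is a small multiple of the order.

Several ingredients have earlier sources. Arguing from positivity, and restoring it by a finite renormalization, goes back to \cite{Ja,CR82}. Proposition \ref{Pup} is a variant of the bound of \cite{MNRS}, for which we give an independent proof. Section \ref{S4} follows the scheme of boundedness and convergence of \cite{Po,KKS,BK}, applied to majorant series.

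Section \ref{S2} introduces the flow equations and the rules for Borel transforms. Section \ref{S3} determines the growth of sums of unsubtracted graphs. The analytic continuation is carried out in section \ref{S4}, and the singularity is established in section \ref{S5}.

\section{The flow equations}\label{S2}

\subsection{The regularized theory}

We put $m=1$ unless the mass is displayed. The ultraviolet cutoff is $\eps^{-1/2}$, where $\eps=e^{-L}$ and $L\ge1$. We write
\[
x=p^2+m^2,\qquad C_s(p)=\int_\eps^se^{-\alpha x}d\alpha\quad(\eps\le s\le\infty),\qquad C=C_\infty,\qquad\int_q=\int\frac{d^4q}{\pi^2}.
\]
Sums of graphs always include symmetry factors and carry no signs. A quartic vertex has the value $\lambda$, which is the bare coupling divided by $-16\pi^2$. All series are formal. A graph is \emph{reduced} if it has no self-energy insertion, and 1PI stands for one-particle irreducible.

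If each line $e$ of a connected graph $\gamma$ carries $\int\rho_e(d\alpha)e^{-\alpha q^2}$, its amplitude is
\begin{equation}\label{schw}
\int\prod_e\rho_e(d\alpha_e)\,\Psi_\gamma(\alpha)^{-2}e^{-Q_\gamma(\alpha,p)},\qquad
\Psi_\gamma=\sum_{\text{spanning trees }\mathsf T}\ \prod_{e\notin\mathsf T}\alpha_e ,
\end{equation}
with $Q_\gamma\ge0$ quadratic in $p$. For positive $\rho_e$ it is therefore positive and largest at $p=0$. For two legs $Q_\gamma=\rho\,p^2$, where the effective resistance $\rho$ is at most $\sum_e\alpha_e$.

The regularized theory has quartic vertices $\lambda$, quadratic vertices $bx+c$, and lines $C_s/J$, where
\[
J=1-\tau b\,(1-e^{-\eps x}),\qquad0\le\tau\le1 .
\]
For $\tau=0$ this is the standard regularization. For $\tau=1$ we have $J/C-bx=(1-b)/C$, so that $b$ is an exact rescaling of the field. Let $\Gamma_{j,s}$ be the sum of the 1PI graphs with $j$ legs, $\Sigma_s=\Gamma_{2,s}$ and $\Gamma_s=\Gamma_{4,s}$. The full propagator is
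\[
G_s=\frac{C_s}{1-M_s},\qquad M_s=\tau b\,(1-e^{-\eps x})+C_s\Sigma_s .
\]
Regarding two-point functions as functions of $p^2$, we fix the series $b(\lambda)$ and $c(\lambda)$ by
\begin{equation}\label{rc}
\Sigma_\infty'(0)=0,\qquad\T\Sigma_\infty=0,\qquad\text{where }\T f=-4f(0)+11f(m^2)-6f(2m^2).
\end{equation}
Note that $\T1=1$ and $\T x=0$. The reason for this mass condition will appear in Lemma \ref{Lpos}. The renormalized coupling is $u=\Gamma_\infty(0)$.

Fix an even $n\ge6$. The quantities $\bar\Gamma_j=G_\infty(0)^{2-j/2}\,\Gamma_{j,\infty}(0)$, $j\ge4$, are dimensionless. With the same normalization, the connected amputated $n$-point function at zero momentum is the sum of $\prod_v\bar\Gamma_{j_v}$ over trees with $n$ legs and valences $j_v\ge4$. The trees with only quartic vertices give a multiple of $u^{n/2-1}$. From now on $O$ denotes either the sum over the remaining trees, or $\bar\Gamma_n$ alone. In both cases
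\[
O=F_L(u),\qquad F_L(u)=\mathcal O(u^{n/2}).
\]

We take one fact from perturbative renormalization theory \cite{KKS,Lo}. For $\tau=0$ the limit $L\to\infty$ exists at each order in $u$, and it is the BPHZ theory with coupling $g=-16\pi^2u$ up to a finite renormalization of the mass. The latter does not affect relations between dimensionless quantities at zero momentum. Hence $F_L\to F$ coefficientwise, where $-(16\pi^2)^{n/2-1}F(-g/16\pi^2)$ is the series (\ref{series}) without its tree term, or its 1PI analogue. The instanton point is $t=1$ in the Borel plane of $u$.

\subsection{Flow equations and skeleton expansion}

Differentiating the lines gives the 1PI flow equations \cite{We}
\begin{equation}\label{flow}
\partial_s\Gamma_{j,s}=\frac12\int_qH_s(q)\sum\Gamma_{j_1+2,s}\,G_s\,\Gamma_{j_2+2,s}\cdots G_s\,\Gamma_{j_i+2,s},\qquad
H_s=\frac{Je^{-sx}}{(1-M_s)^2}.
\end{equation}
The sum runs over the ordered partitions of the legs into $i\ge1$ nonempty sets of even sizes $j_1,\dots,j_i$. The ends of the chain carry the momenta $\pm q$. The initial values are $\Gamma_\eps=\lambda$ and $\Sigma_\eps=bx+c$. The same formula holds for any variation of the bare inverse propagator, with $H$ equal to $-G^2$ times that variation.

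A \emph{skeleton} is a connected quartic graph with at least six legs and no self-loop, in which every set of two or more vertices has at least six outgoing half-lines, legs included. For $j\ge6$, $\Gamma_{j,s}$ is the sum of the 1PI skeletons with $j$ legs, lines $G_s$ and vertices $\Gamma_s$ \cite{Dy49}. Indeed, the number of outgoing half-lines is a submodular function of the vertex set, and it is at least four in a reduced graph. The maximal sets for which it equals four therefore partition the vertices, and contracting them gives the skeleton. Thus the equations (\ref{flow}) for $j=2,4$ form a closed system.

\subsection{Some properties of the Borel transform}\label{S23}

For $A=\sum_jA_j\lambda^j$ put $\hat A(t)=\sum_{j\ge1}A_jt^{j-1}/(j-1)!$. Let $\B_R$ be the set of $A$ for which $\hat A$ converges in $|t|<R$. The symbols $A\preceq B$, $|A|$ and $\sup A$ are meant coefficient by coefficient.

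Products of series correspond to convolutions, with constant terms acting as point masses at $0$. The operator $D=-\lambda^2\partial_\lambda$ multiplies $\hat A$ by $-t$. The substitution $\lambda\mapsto\lambda/(1-B\lambda)$, with $B$ constant, multiplies it by $e^{Bt}$. For a series $\varphi$ let $A^\varphi=A(\lambda/(1+\lambda\varphi))$. The formulas of Taylor and Lagrange in the variable $1/\lambda$ read
\begin{equation}\label{TL}
A^\varphi=\sum_{i\ge0}\frac{\varphi^iD^iA}{i!},\qquad
A=\sum_{i\ge0}\frac{(-D)^i}{i!}\big(\varphi^i(1+D\varphi)A^\varphi\big).
\end{equation}
If the data on the right have Borel transforms holomorphic in a convex neighbourhood of $0$, the transforms of these sums converge locally uniformly there. This class of series is also stable under division by $\lambda$, and under insertion into a convergent power series, when the constant term vanishes. These rules are classical; see \cite{Sa}.

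Let $\beta=3/2$, which is the one-loop coefficient, and $f(\lambda)=\lambda/(1-\beta L\lambda)$. For $0<r<2$ define
\[
\|A\|=|A_0|+\int_0^r\widehat{|A|}(t)\,e^{-\sigma t}dt,\qquad\sigma=\Big(\beta+\frac1{16}\Big)L .
\]
This norm is submultiplicative and monotone in $|A|$. It satisfies $\|\lambda\|\le1/\sigma$ and $\|DA\|\le r\|A\|$. Since $\widehat{|A|}$ is nondecreasing,
\begin{equation}\label{point}
|\hat A(t)|\le e\sigma\|A\|\,e^{\sigma|t|}\qquad(|t|\le r-1/\sigma).
\end{equation}

\begin{lemma}\label{Limp}
Let $\A,\A'\succeq0$ belong to $\B_R$, let $r<R$, and let $L\ge L_0(r,\A,\A')$. If $X\succeq0$ has no constant term and
\begin{equation}\label{imp}
X\preceq f\big(\lambda+X^2(1+LX)^2\A(X)\big),
\end{equation}
then $\|X/\lambda\|\le50$, $\|X\|\le32/L$ and $\|\A'(X)\|\le\A'(0)+1$.

In particular, if $X\preceq\lambda+X^2\A(X)$, then $\A'(X)\in\B_R$.
\end{lemma}
\begin{proof}
Let $K_0=50^2\,33^2(\A(0)+1)$ and $X_\psi=\lambda/(1-\lambda(\beta L+\psi))$. Suppose that $\psi\succeq0$ and $\|\psi\|\le K_0$. For large $L$ the geometric series gives the first two bounds for $X_\psi$. Write $\A'=\A'(0)+\lambda\A''$. By (\ref{TL}),
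\[
\|\A''(X_\psi)\|\le e^{rK_0}\|\A''(f(\lambda))\|\le e^{rK_0}\Big(\A''(0)+\int_0^r\widehat{\A''}\Big).
\]
So the third bound also holds for $X_\psi$, both for $\A'$ and for $\A$.

Now take $\psi=(X/\lambda)^2(1+LX)^2\A(X)$. Then (\ref{imp}) gives $X\preceq X_\psi$. The coefficients of $\psi$ up to order $j$ are thus bounded in terms of those up to order $j-1$. By induction every truncation of $\psi$ has norm at most $K_0$, and the bounds follow. The hypothesis of the last assertion implies (\ref{imp}) for every $L$.
\end{proof}

\section{Large order bounds for unsubtracted graphs}\label{S3}

The instanton action enters through the sharp Sobolev inequality on $\mathbb R^4$ \cite{Au},
\begin{equation}\label{sob}
\frac{16\pi^2}{4!}\int h^4\le\frac1{16}\Big(\int|\nabla h|^2\Big)^2 .
\end{equation}
We also use Aubin's version for the unit torus: the constant may be replaced by any larger one if a suitable multiple of $\int h^2$ is added to $\int|\nabla h|^2$.

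\subsection{The upper bound}

Put $\chi(\alpha)=\min(1,e^{1-\alpha})$.

\begin{proposition}\label{Pup}
For even $n\ge6$ let
\[
S_k=\sum_\gamma\int\prod_e\chi(\alpha_e)\,d\alpha_e\ \Psi_\gamma^{-2}\,\max\big(1,\max_e\alpha_e^{-1/2}\big),
\]
where $\gamma$ runs over the skeletons with $n$ legs and $k$ vertices. Then $\sum_kS_k\lambda^k\in\B_1$.
\end{proposition}

We first treat a single window of scales, using the ordinary Feynman rules per unit volume. Let $1/2\le r<1$, $z=re/k$ and $W\ge1$. Consider the covariance $\Delta(p)=\int_{e^{-W}}^\infty\chi(\alpha)e^{-\alpha p^2}d\alpha$ and the vertices
\[
\V_4(\phi)=\frac{16\pi^2z}{4!}\phi^4,\qquad
\V_*(\phi)=ke^{2W}\sum_{N=6,8,\dots}\Big(\frac{\eta\,e^{-W/2}\phi}{\sqrt k}\Big)^N .
\]
Each leg carries the constant field $\phi_0=\eta\sqrt k$. The \emph{degree} of a graph with valences $N_v$ is $\sum_v(N_v/2-1)$. Let $P'$ and $P''$ be the sums of the connected graphs of degree at most $k$ without, respectively with, a vertex from $\V_*$. Single vertices are included.

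\begin{lemma}\label{Lwin}
There is $\eta=\eta(r)\in(0,1)$ such that $P'+e^{W/2}P''\le k$ for every $W$ and all $k\ge k_0(r,W)$.
\end{lemma}
\begin{proof}
In this proof $K$ depends only on $r$. We have $\Delta(0)\le2$. For small $\eta$, the least solution of $\psi=\phi_0+\Delta(0)(\V_4+\V_*)'(\psi)$ is at most $2\phi_0$. Marking a vertex, we see that the trees contribute at most $\V_4(2\phi_0)\le K\eta^4k$ to $P'$, and at most $\V_*(2\phi_0)\le K\eta^{12}e^{-W}k$ to $P''$.

A fixed graph with $l$ loops is proportional to $k^{1-l}$, and there are finitely many graphs of each degree. Choose $\theta>0$ with $(1+\theta)^4r\le1$. We will show that the sum $P_j$ of the connected graphs of degree $j\le k$ satisfies
\begin{equation}\label{Pj}
P_j\le k(1+\theta)^{-j}.
\end{equation}
By dominated convergence the graphs with loops then contribute $o(k)$ at fixed $W$, and the lemma follows.

Periodize $\Delta$ on a torus of side $\ell\ge1$. Its kernel is positive, so this increases each connected amplitude per unit volume, as one sees by unfolding along a spanning tree. The Cameron--Martin norm satisfies $\|h\|_\Delta^2\ge\max(\int|\nabla h|^2,\frac12\int h^2)$. By Aubin's inequality we can fix $\ell=\ell(r)$ so that
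\[
\int\V_4(h)\le\frac ck\|h\|_\Delta^4,\qquad c=\frac{(1+\theta)re}{16}.
\]
Also $\|h\|_\infty\le K_1e^{W/2}\|h\|_\Delta$ with an absolute constant $K_1\ge1$. Hence the norm
\[
\mathcal N(h)=\max\Big\{\Big(\frac kc\int\V_4(h)\Big)^{1/4},\ K_1^{-1}e^{-W/2}\|h\|_\infty\Big\},
\]
which does not depend on $k$, is at most $\|h\|_\Delta$. For the Gaussian field $\phi$ of covariance $\Delta$, concentration \cite{Le} gives $\mathbb P(\mathcal N>\mathbb E\mathcal N+y)\le e^{-y^2/2}$. Put $R=\max(\frac12,\mathcal N(\phi+\phi_0)/\sqrt k)$. Since $\mathcal N(\phi_0)\le K\eta\sqrt k$, we obtain for small $\eta$, large $k$ and $k/2\le i\le k$
\[
\mathbb E\,R^{4i}\le(1+\theta)^i\Big(\frac{4i}{ek}\Big)^{2i}.
\]

Let $\V_\xi$ be $\V_4+\V_*$ with the term $\phi^N$ multiplied by $\xi^{N/2-1}$. Let $\mathcal Z_i$ be the expectation of the coefficient of $\xi^i$ in $\exp\int\V_\xi(\phi+\phi_0)$. For fixed $\phi$ all these coefficients are nonnegative, and we may bound them by evaluating at $\xi=i/(ckR^4)$. Then $\xi R^2\le K$, so
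\[
\int\V_\xi\le k\xi R^4\Big(c+\sum_{N\ge6}(K\eta)^N(\xi R^2)^{N/2-2}\Big)\le i\,(1+K\eta^6).
\]
For small $\eta$ it follows that
\[
\mathcal Z_i\le\big((1+\theta)eck/i\big)^i\,\mathbb E\,R^{4i}\le\big((1+\theta)^3ri/k\big)^i\le(1+\theta)^{-i}.
\]
Take $\nu=\lfloor k/j\rfloor$ and $i=\nu j$. The graphs with $\nu$ components of degree $j$ show that $P_j^\nu/\nu!\le\mathcal Z_i$. This gives (\ref{Pj}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pup}]
We begin with the rough estimate of \cite{FMRS}. For $t=0,1,\dots$ let $\gamma_t$ consist of the lines with $\alpha_e<e^{-t}$. The scale $j_e$ of a line is the number of $t$ with $e\in\gamma_t$, and legs have scale $0$. A component $c$ of $\gamma_t$ with $V$ vertices and $E$ lines has $N_c=4V-2E\ge6$ free half-lines. Put
\[
T=\sum_t\sum_c(N_c/2-2),\qquad\text{so that}\quad T\ge\max_ej_e,\quad6T\ge\sum_t\sum_cN_c .
\]
Keep in $\Psi_\gamma$ one spanning tree which spans all components of all $\gamma_t$. The integral over a given assignment of scales is then at most $K^ke^{-T}e^{T/2}$.

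The sum $\sum_t\sum_cN_c$ equals the sum, over the $4k$ half-lines, of the difference between the largest scale at the vertex and the scale of the half-line. These differences determine all the scales. Hence the sum of $e^{-T/4}$ over assignments is at most $K^k$. The weighted number of graphs is at most $K^kk!$. So $S_k$ is finite, and for a suitable constant $A$ the region $T>Ak$ contributes at most $k!$.

Let $T\le Ak$, and let $W$ be an integer. For some residue class of $t$ modulo $W$, the sum of the $N_c$ over that class is at most $6Ak/W$. At the price of a factor $\eta^{-12Ak/W}$ we may attach a weight $\eta^{2N_c}$ to each of these components. We sum over the class and divide all $\alpha_e$ by a common number in $[1,e^W]$, so that the class becomes $t=W,2W,\dots$. As $\chi$ is nonincreasing, this costs a factor depending only on $W$ and $n$. Up to another such factor, the weight $\max(1,\max_e\alpha_e^{-1/2})$ is at most $e^{WI/2}$, where $I$ is the number of $i\ge1$ with $\gamma_{iW}\ne\emptyset$.

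Let $P^{(d)}(\phi)$ be the sum, with these weights, of all skeletons with at most $k$ vertices $\V_4$ and any number of legs $\phi$, restricted to $\alpha_e\ge e^{-dW}$. We claim that $P^{(d)}(\phi_0)\le k$ for all $d\ge1$.

Contract the components of $\gamma_W$ and use $\Psi_\gamma\ge\Psi_{\gamma/\gamma_W}\prod_c\Psi_c$. There are no components if $d=1$. Otherwise they are skeletons, and after rescaling they sum to a vertex which is bounded, coefficientwise in $\phi$, by $e^{2W}P^{(d-1)}(\eta^2e^{-W/2}\phi)$. By induction the coefficient of $\phi^N$ in $P^{(d-1)}$ is at most $k\phi_0^{-N}$, so this vertex is bounded by $\V_*$. The quotient graph has degree at most $k$, because $N_c/2-1$ does not exceed the number of vertices of $c$. If there is a component, then $I\le1+\sum_cI_c$. Therefore $P^{(d)}(\phi_0)\le P'+e^{W/2}P''\le k$.

Letting $d\to\infty$ we get $S_k\le k!+K(W,n)\,k\,\eta^{-12Ak/W}z^{-k}$ for large $k$. Since $\eta$ does not depend on $W$, we conclude that $\limsup_k(S_k/k!)^{1/k}\le1/r$ for every $r<1$.
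\end{proof}

\subsection{The lower bound}

Let $a(\lambda)=\sum_ka_k\lambda^k$ be the sum, at zero momentum, of the reduced 1PI four-leg graphs with lines $\Delta=\int_{\alpha_0}^\infty e^{-\alpha x}d\alpha$.

\begin{proposition}\label{Plow}
For every $R\in(1,2)$ there is $\alpha_0\in(0,1)$ such that $a\notin\B_R$.
\end{proposition}
\begin{proof}
Let $\V(\phi)=\frac{16\pi^2}{4!}\int_{\mathcal O}\phi^4$, where $\mathcal O$ is a ball. Take a near optimizer $h$ of (\ref{sob}) with Fourier transform in $C_c^\infty$, and dilate it until $\int h^2$ is negligible against $\int|\nabla h|^2$. For small $\alpha_0$ and large $\mathcal O$ we obtain $\|h\|_\Delta=1$ and $16\V(h)>1/R$. Conditioning the Gaussian field on its component along $h$, Jensen's inequality gives $\mathbb E\V^k\ge(4k-1)!!\,\V(h)^k$. Hence the series $\mathcal Z=\mathbb E\,e^{\lambda\V}$ is not in $\B_R$.

On $\mathcal O\times\mathcal O$ the kernel of $\Delta$ lies between two positive constants. Let $\rho$ be the least series such that the interacting two-point function is $\preceq\rho\Delta$ there, and put $X=\lambda\rho^2$. The four-point function on $\mathcal O^4$ is then $\preceq K\rho^2(1+a(X))$. Gaussian integration by parts, and differentiation in $\lambda$, give
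\[
\rho\preceq1+KX(1+a(X)),\qquad\lambda\partial_\lambda\log\mathcal Z\preceq KX(1+a(X)).
\]
Suppose that $a\in\B_R$. Since $\lambda\preceq X$, the first inequality gives $X\preceq\lambda+X^2\A(X)$ with $\A\in\B_R$. By Lemma \ref{Limp} and the second inequality, $\mathcal Z\in\B_R$. This is a contradiction.
\end{proof}

\section{Analytic continuation of the Borel transform}\label{S4}

\begin{theorem}\label{T1}
The series $\hat F$ converges near $0$ and extends holomorphically to
\[
\mathcal D=\{t:\ |t|<1,\ |t|-\mathrm{Re}\,t<1/30\}\supset[0,1).
\]
On each compact subset of $\mathcal D$ we have $|\hat F_L-\hat F|\le e^{-L/8}$ for all $\tau$ and all large $L$.
\end{theorem}

From now on $K$ denotes constants depending only on $n$, and $\A$ denotes series in $\B_1$ with nonnegative coefficients depending only on $n$. Both may change from line to line. We fix $r<1$ in the norm and take $L\ge L_0(r)$. Momentum derivatives $\partial^w$ have order $|w|\le3$.

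\subsection{Propagator bounds}

For a momentum or a list of momenta $p$ put
\[
\mu=\max(1,1/s),\qquad\nu=\mu\,e^{-s/2},\qquad\Omega(p)=(\eps\mu)^{1/4}(1+|p|^2/\mu)^{1/2}.
\]
Then $\int_\eps^\infty\nu\,ds\le L+2$. For the finitely many exponents $a>0$ used below,
\begin{equation}\label{ints}
\int_\eps^s\nu\mu^{-a}\le K\mu^{-a},\qquad\int_s^\infty\nu\mu^{a}\le K\mu^{a},
\end{equation}
where the right sides are taken at $s$. From $|\partial^we^{-\alpha x}|\le K\alpha^{|w|/2}e^{-\alpha x/2}$ and $\eps\mu\le1$ we get
\begin{gather}
C_s\le\int_0^\infty\chi(\mu\alpha)e^{-\alpha p^2}d\alpha,\qquad
|\partial^wC_s|\le\frac{K\mu^{-|w|/2}}{p^2+\mu},\qquad
|\partial^w\partial_LC_s|\le\frac{K\mu^{-|w|/2}\,\Omega}{p^2+\mu},\label{pb1}\\
|\partial^w(1-e^{-\eps x})|+|\partial^w\partial_Le^{-\eps x}|\le K\mu^{-|w|/2}\min(1,\Omega),\qquad
\int_qe^{-sx}\Big(1+\frac{q^2}\mu\Big)^{1/2}\le K\mu\nu.\label{pb2}
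\end{gather}
The one-loop coefficient is $\beta_s=3\int_qe^{-sx}C_s\le K\nu$. By (\ref{schw}),
\begin{equation}\label{oneloop}
\beta L-K\le\int_\eps^\infty\beta_s\,ds=\frac32\int_\eps^\infty\!\!\int_\eps^\infty\frac{e^{-\alpha-\alpha'}}{(\alpha+\alpha')^2}\,d\alpha\,d\alpha'\le\beta L .
\end{equation}

\subsection{Boundedness}

Let $U_s,V,Y$ be the least series such that, for all momenta and all $s$,
\[
|\Gamma_{s'}|\preceq U_s\ \ (s'\le s),\qquad
\mu^{|w|/2}|\partial^w\Gamma_s|\preceq V\ \ (w\ne0),\qquad
|b|,\ \mu^{|w|/2}|\partial^wM_s|\preceq Y .
\]
Put $X=(U_\infty+V)(1-Y)^{-6}$. The inequalities below show, by induction on the order, that all coefficients are finite.

\begin{lemma}\label{Lbd}
The series $X$ satisfies (\ref{imp}), and $Y\preceq KX+LX^2\A(X)$. Moreover
\begin{equation}\label{run}
\|\lambda^{-j/2}\Gamma_{j,\infty}(0)\|\le K\quad(6\le j\le n),\qquad
\frac1u=\frac1\lambda-\beta L+\varphi\quad\text{with }\|\varphi\|\le K .
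\end{equation}
\end{lemma}
\begin{proof}
A 1PI skeleton with $j$ legs has $k\ge j/2$ vertices and $2k-j/2$ lines. Route the external momenta through a spanning tree. Then $\partial^w$ produces at most $Kk^3$ terms, each with at most three differentiated factors. An undifferentiated line is bounded by $C_s/(1-Y)$, with no constant. For the others we use (\ref{pb1}) and $e^{-\mu\alpha}\le\chi(\mu\alpha)$. Each derivative costs at most one more power of $(1-Y)^{-1}$. Put $X_0=(U_\infty+V)(1-Y)^{-4}$. By (\ref{schw}), scaling and Proposition \ref{Pup},
\begin{equation}\label{skel}
|\partial^w\Gamma_{j,s}|\preceq\mu^{2-j/2-|w|/2}X_0^{j/2}\A(X_0)\qquad(6\le j\le n).
\end{equation}
In (\ref{flow}) no derivative acts on $H_s$, and $|H_s|\preceq e^{-sx}(1-Y)^{-3}$. For $j=4$, a term with $k\ge2$ vertices thus contains at most $2k+3\le4k$ factors $(1-Y)^{-1}$. We obtain
\begin{equation}\label{dG}
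|\partial^w\partial_s\Gamma_s|\preceq\nu\mu^{-|w|/2}X_0^2\A(X_0).
\end{equation}
Integration from $\eps$ for $w\ne0$ gives $V(1-Y)^{-4}\preceq X^2\A(X)$.

\emph{The two-point function.} Now (\ref{flow}) gives $|\partial_s\Sigma_s|\preceq K\nu\mu X$, and $|\partial^w\partial_s\Sigma_s|\preceq\nu\mu^{1-|w|/2}X^2\A(X)$ for $w\ne0$. The first condition in (\ref{rc}) yields $|b|\preceq LX^2\A(X)$. Integration from $\eps$ then yields $|\partial^w\Sigma_s|\preceq\mu^{1-|w|/2}LX^2\A(X)$ for $|w|=2,3$. The gradient of $\Sigma_s$ vanishes at $p=0$. Since $\T1=1$, the second condition in (\ref{rc}) expresses $\Sigma_\infty(0)$ by differences of $\Sigma_\infty$, which are already bounded. We integrate $\Sigma_s(0)$ from $s=\infty$. Taylor's formula gives, for all $w$,
\begin{equation}\label{Sig}
|\partial^w\Sigma_s|\preceq\mu^{-|w|/2}(p^2+\mu)\big(KX+LX^2\A(X)\big).
\end{equation}
With (\ref{pb1}) and (\ref{pb2}) this proves the bound on $Y$.

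\emph{The four-point function.} The chains in (\ref{flow}) with two vertices are bounded in total by $\beta_sU_s^2(1-Y)^{-4}$, because the one-loop integral is largest at zero momentum. Hence
\[
U_s\preceq\lambda+\mathcal R+\int_\eps^s\beta_{s'}U_{s'}^2\,ds',\qquad\mathcal R=LX^2\big(KY+X\A(X)\big).
\]
By (\ref{oneloop}), $U_\infty\preceq f(\lambda+\mathcal R)$. We also have $X\preceq U_\infty+V+6XY$, and $f(A)+B\preceq f(A+B)$ for $A,B\succeq0$. This proves (\ref{imp}). Lemma \ref{Limp} now gives $\|Y\|\le K/L$ and, with (\ref{skel}), the first part of (\ref{run}).

\emph{The running coupling.} Let $u_s=\Gamma_s(0)$. Since $|\Gamma_s(0,0,q,-q)-u_s|\preceq K|q|\mu^{-1/2}V$, we have
\[
\partial_su_s=\beta_su_s^2+\lambda^2e_s,\qquad|e_s|\preceq\nu E,\qquad E=(X/\lambda)^2\big(KY+X\A(X)\big),
\]
and $\|E\|\le K/L$. Write $1/u_s=1/\lambda-\int_\eps^s\beta_{s'}ds'+\varphi_s$. Then $\partial_s\varphi_s=-e_s(\lambda/u_s)^2$. So $\bar\varphi=\sup_s|\varphi_s|$ obeys
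\[
\bar\varphi\preceq(L+2)E\,(1+\beta L\lambda+\lambda\bar\varphi)^2 .
\]
The right side has norm at most $K(2+\|\bar\varphi\|/\sigma)^2$. Induction on the order of truncation gives $\|\bar\varphi\|\le9K$ for large $L$. With (\ref{oneloop}) this completes the proof.
\end{proof}

\subsection{Convergence}

Let $\delta$ be $\partial_L$ or $\partial_\tau$, taken at fixed $u$ and $s$, with the result re-expanded in $\lambda$.

\begin{lemma}\label{Lcv}
We have $\|O\|\le K$ and $\|\delta O\|\le Ke^{-L/4}$.
\end{lemma}
\begin{proof}
We start with an integration rule. Let $w_0\ge1$. Suppose that $h_\infty(0)=0$ and that, for $|w|\le w_0$,
\[
|\partial^w\partial_sh_s|\le\nu\mu^{-|w|/2}\Omega,\qquad|\partial^w(h_\eps-\mathrm{const})|\le\eps^{|w|/2}.
\]
Then $|\partial^wh_s|\le K\mu^{-|w|/2}\Omega$ for $|w|\le w_0$. To see this, note that $\Omega$ is comparable to $\eps^{1/4}(\mu^{1/4}+|p|\mu^{-1/4})$, and use (\ref{ints}). For $w\ne0$ integrate from $\eps$. For $h_s(0)$ integrate from $\infty$. The difference $h_s(p)-h_s(0)$ has $s$-derivative at most $K\nu\eps^{1/4}|p|\mu^{-1/4}$, by the mean value theorem if $|p|^2\le\mu$ and directly otherwise. It is integrated from $\eps$.

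Let $U',Y'$ be the least series with
\[
\mu^{|w|/2}|\partial^w\delta\Gamma_s|\preceq\Omega U',\qquad
\mu^{|w|/2}|\partial^w\delta M_s|\preceq\Omega Y',\qquad|\delta b|\preceq Y',
\]
and put $Q=(1-Y)^{-6}U'+X(1+Y')$. Apply $\delta$ to the skeleton expansion and to (\ref{flow}). Exactly one factor is varied, and it acquires a weight $\Omega$. The weight of a vertex is at most the sum of the weights of its lines and legs. On a line of the skeleton we use
\[
\frac{(1+q^2/\mu)^{1/2}}{q^2+\mu}=\int_0^\infty(\pi\mu\alpha)^{-1/2}e^{-\alpha(q^2+\mu)}d\alpha ,
\]
and the factor $(\mu\alpha)^{-1/2}$ is covered by Proposition \ref{Pup}. The argument for (\ref{skel}) and (\ref{dG}) therefore gives
\begin{gather}
|\partial^w\delta\Gamma_{j,s}|\preceq\mu^{2-j/2-|w|/2}\,\Omega\,X\A(X)Q\qquad(6\le j\le n),\label{dskel}\\
|\partial^w\partial_s\delta\Gamma_s|\preceq\nu\mu^{-|w|/2}\,\Omega\,X\A(X)Q,\qquad
|\partial^w\partial_s\delta\Sigma_s|\preceq K\nu\mu^{1-|w|/2}\,\Omega\,Q .\notag
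\end{gather}

At $s=\infty$, $\delta\Gamma_s(0)=0$ and $\delta\Sigma_s$ obeys (\ref{rc}). At $s=\eps$,
\[
\delta\Gamma_s=\delta\lambda-(\delta\eps)\,\partial_s\Gamma_s,\qquad\delta\Sigma_s=(\delta b)\,x+\mathrm{const},
\]
because $\partial_s\Sigma_s$ is independent of $p$ there. Here $|\delta\eps|\le\eps$, and $\partial_s\Gamma_s$ is bounded by (\ref{dG}). The integration rule for $\delta\Gamma_s$ gives $U'\preceq X\A(X)Q$.

The rule also applies to the second derivatives of $\delta\Sigma_s$, with $w_0=1$. It gives $|\partial^w\delta\Sigma_s|\preceq K\mu^{1-|w|/2}\Omega Q$ for $|w|=2,3$, and in particular $|\delta b|\preceq KQ$. Continuing as for (\ref{Sig}), we find $|\partial^w\delta\Sigma_s|\preceq K\mu^{-|w|/2}(p^2+\mu)\Omega Q$ for all $w$. Together with (\ref{pb1}), (\ref{pb2}) and (\ref{Sig}) this gives
\[
Y'\preceq KQ+KX+LX^2\A(X).
\]

Inserting the bounds on $U'$ and $Y'$ into the definition of $Q$, we get $Q\preceq A+BQ$. Here $A,B\succeq0$ have no constant term and have norm at most $K/L$. Hence $Q\preceq A/(1-B)$, so $\|Q\|$ and $\|Y'\|$ are at most $K/L$. Finally $O$ is a polynomial in $u$, in $G_\infty(0)^{-1}=e^\eps(1-M_\infty(0))$ and in the $\Gamma_{j,\infty}(0)$. At $s=\infty$ we have $\Omega(0)=e^{-L/4}$, and (\ref{dskel}) gives the result.
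\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\begin{proof}
Let $A=(\delta F_L)(f(\lambda))$. By (\ref{run}), $A^\varphi=\delta O$. The second formula in (\ref{TL}) and Lemma \ref{Lcv} give $\|A\|\le Ke^{-L/4}$. In the same way $F_L\in\B_r$. Since $\hat A=e^{\beta Lt}\delta\hat F_L$, (\ref{point}) gives
\[
|\delta\hat F_L(t)|\le KL\exp\Big[L\Big(-\frac14+\frac1{16}+\beta(|t|-\mathrm{Re}\,t)\Big)\Big]\le KLe^{-11L/80}
\]
for $t\in\mathcal D$ with $|t|\le r-1/\sigma$. The radius $r<1$ is arbitrary. Integrating in $L$ and in $\tau$, we see that $\hat F_L$ converges at the stated rate to a holomorphic function on $\mathcal D$ which does not depend on $\tau$. Taking $\tau=0$ identifies its Taylor series with $\hat F$.
\end{proof}

\section{The instanton singularity}\label{S5}

\begin{theorem}\label{T2}
$\hat F$ has no holomorphic extension to a neighbourhood of $[0,1]$.
\end{theorem}

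In this section $\tau=1$ and $\eps=e^{-L}$ is fixed. The mass varies so that
\[
L'=-\log(\eps m^2)\in[L/2,L].
\]
By scaling, the theory with mass $m$ is the theory with unit mass and cutoff parameter $L'$. Until the end of the proof, a bar denotes the coefficientwise supremum over $L'$.

\subsection{An expansion with positive coefficients}

Let $h=h(\kappa)$ be a series in a new variable $\kappa$, independent of $m$. Define $\G$ by
\begin{equation}\label{pos}
\G^{-1}=(1-h)\,C^{-1}+\T\Pi-\Pi .
\end{equation}
Here $\Pi=\Pi_2$, and $\Pi_j$ is the sum of the reduced 1PI graphs with $j$ legs, lines $\G$ and vertices $\kappa$. Put
\[
v_j=m^{j-4}\Pi_j(0),\qquad\varpi=-\Pi'(0),\qquad Z=1-h+\varpi .
\]
This is the theory of section \ref{S2} with a rescaled field. Indeed, the Dyson equation and (\ref{rc}) are satisfied by
\begin{equation}\label{dict}
G_\infty=Z\G,\qquad\lambda=\kappa/Z^2,\qquad b=\varpi/Z,\qquad\Gamma_{j,\infty}=Z^{-j/2}\Pi_j\quad(j\ge4).
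\end{equation}
We choose $h$ by
\begin{equation}\label{h}
h=\frac{2\bar\varpi}{1-h-2\bar\varpi}.
\end{equation}
This is a recursive definition, because a coefficient of $\varpi$ involves only lower coefficients of $h$. Both $h$ and $\varpi$ are $\mathcal O(\kappa^2)$.

Call a series \emph{positive} if each coefficient, as a function of $p^2$, is the Laplace transform of a positive measure on $[0,\infty)$.

\begin{lemma}\label{Lpos}
$\G-C$ is positive, and $\G\preceq\Theta C$ with $\Theta=(1-h-23\bar\varpi)^{-1}$. Consequently $0\preceq\Pi_j(p)\preceq\Pi_j(0)$.
\end{lemma}
\begin{proof}
Scale to $m=1$, and argue by induction on the order. If $\G$ is positive up to some order, then (\ref{schw}) gives $\Pi=\int e^{-\rho p^2}\mathsf m(d\rho)$ with $\mathsf m\succeq0$ up to the next order. Moreover $\varpi=\int\rho\,\mathsf m(d\rho)$.

With $\xi=1-e^{-\rho}$ we have $\T e^{-\rho p^2}=1+\xi-6\xi^2$. This is at most $e^\rho$ for every $\rho$, and it is at most $0$ for $\rho\ge\log2$. For $\rho<\log2$ we write $e^{-\rho p^2}=e^\rho-e^\rho(1-e^{-\rho x})$. It follows that
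\[
\Pi-\T\Pi=P-x\Phi,\qquad\Phi=\int_{\rho<\log2}\mathsf m(d\rho)\,e^\rho\int_0^\rho e^{-\alpha x}d\alpha ,
\]
with $P$ positive. As a function of $x$, $\Phi$ is the Laplace transform of a positive measure of mass $\preceq2\bar\varpi$. Now
\[
\G=\frac{\G_0}{1-P\G_0},\qquad\G_0=\frac C{1-h}\sum_{i\ge0}\Big(-\frac{e^{-\eps x}\Phi}{1-h}\Big)^i .
\]
In the variable $x$, $C$ has the density $1_{\alpha\ge\eps}$. Its convolution with a positive measure is at most the mass of that measure times $1_{\alpha\ge\eps}$. By (\ref{h}), the density of $\G_0$ is therefore
\[
\succeq\frac{1_{\alpha\ge\eps}}{1-h}\Big(1-\frac{2\bar\varpi}{1-h-2\bar\varpi}\Big)=1_{\alpha\ge\eps}.
\]
So $\G_0-C$ and $\G-C$ are positive, which completes the induction. The upper bound follows from $|\Pi-\T\Pi|\preceq23\varpi x$, and the last assertion from (\ref{schw}).
\end{proof}

We can now bound $v_4$ from below by keeping only some of the graphs.

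\begin{lemma}\label{Llow}
Let $L'=L$, $1\le d\le k_0$ and $\eps\le\alpha_0/k_0$. With $a$ as in Proposition \ref{Plow}, the coefficient of $\kappa^{k_0+d}$ in $v_4$ is at least
\[
e^{-8}a_{k_0}\binom{k_0}dI^d,\qquad\text{where }I\ge\beta L-\beta\log(k_0/\alpha_0)-K .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{Lpos} we may replace $\G$ by $C$. Take a graph counted in $a_{k_0}$, with all $\alpha_e\ge\alpha_0$. Replace $d$ of its vertices by one-loop bubbles, in any of the three channels, with parameters $\alpha,\alpha'\in[\eps,\alpha_0/k_0]$. The new graph is reduced, and its small parameters identify the bubbles.

The polynomial $\Psi$ is the determinant of the form $\sum_e\alpha_ei_e^2$ on the cycle space. A bubble contributes a factor $\alpha+\alpha'$ and otherwise acts as one line of resistance at most $\alpha_0/k_0$. The current in this line is the sum of the currents in two adjacent old lines. So the form on the old cycle space, of dimension $k_0-1$, grows at most by the factor $1+4/k_0$. Its determinant grows at most by $e^4$. Each bubble then gives $I=\frac32\iint e^{-\alpha-\alpha'}(\alpha+\alpha')^{-2}d\alpha\,d\alpha'$ over $[\eps,\alpha_0/k_0]^2$, which has the stated lower bound.
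\end{proof}

\subsection{The flow in the mass}

\begin{lemma}\label{Lmass}
We have $\varpi\preceq L\Theta(v_4-\kappa)$. With $\Xi=\Theta^n/(1-KL\Theta^3\bar v_4)$ and $4\le j\le n-2$,
\begin{equation}\label{hier}
\Big|\Big(\partial_{L'}+\frac j2-2\Big)v_j\Big|\preceq K\,\Xi\,\Big(Lv_{j+2}+\sum_{i\ge2}\ \sum_{j_1+\dots+j_i=j}v_{j_1+2}\cdots v_{j_i+2}\Big),
\end{equation}
where $j_1,\dots,j_i$ are even and positive.
\end{lemma}
\begin{proof}
We estimate in units where $m=1$. The tadpole does not contribute to $\varpi$. In the other graphs we use $\rho\le\sum_e\alpha_e$. The factor $\alpha_e$ replaces $\G$ by $-\G'$ on the line $e$. Cutting that line leaves a reduced 1PI four-leg graph with at least two vertices. Hence
\[
\varpi\preceq\frac12(v_4-\kappa)\int_q(-\G')=\frac12(v_4-\kappa)\int_0^\infty\G\,dq^2\preceq\frac{L+1}2\,\Theta\,(v_4-\kappa).
\]

Now differentiate in $m^2$ at fixed $\eps$ and $\kappa$. The bare inverse propagator in (\ref{pos}) has the derivative $(1-h)(1+\eps x)e^{\eps x}+\dot c$, where $\dot c=d(\T\Pi)/dm^2$. So the $\Pi_j$ obey (\ref{flow}) with
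\[
|H|\preceq\Theta^3(1+|\dot c|)\,(1+\eps x)e^{-\eps x}x^{-2}.
\]
The integral $\int_q(1+\eps x)e^{-\eps x}x^{-2}$ is at most $L+2$. With one or more further factors $C(q)$ it is at most $K$.

The equation for $j=2$, together with the explicit dependence of $\T$ on $m$, gives $|\dot c|\preceq KL\Theta^3(1+|\dot c|)v_4+23\varpi$. Thus $1+|\dot c|\preceq\Theta/(1-KL\Theta^3\bar v_4)$. The equations for $j\ge4$ at zero momentum now give (\ref{hier}), by Lemma \ref{Lpos} and $\partial_{L'}=-m^2\partial_{m^2}$.
\end{proof}

\subsection{A norm adapted to the segment}

We need a norm which respects positivity and detects a singularity at $1$, but is insensitive to singularities away from $[0,1]$. For $0<t_1<1$, an integer $k_1\ge1$ and $z>0$ put
\[
[A]=[A]_z=\sum_{j\le k_1}|A_j|z^j+z^{k_1}\int_0^{t_1}|\hat A^{(k_1)}(t)|\,e^{-t/z}dt .
\]
It is defined when $\hat A$ is holomorphic near $[0,t_1]$. Clearly $|A|\preceq B$ implies $[A]\le[B]$. For $z<z'$,
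\begin{equation}\label{cont}
[A]_z\le[A]_{z'}\le(z'/z)^{k_1}e^{1/z-1/z'}[A]_z,\qquad[A-A_0]_z\le(z/z')[A]_{z'} .
\end{equation}

The norm is submultiplicative. Indeed, $\mathsf n(R)=|R_0|+\int_0^{t_1}|\hat R|e^{-t/z}dt$ is submultiplicative and $\mathsf n(\kappa)\le z$. Moreover $[A]$ is the minimum of $\sum_j|P_j|z^j+z^{k_1}\mathsf n(R)$ over all decompositions $A=P+\kappa^{k_1}R$ with $P$ a polynomial, and such decompositions can be multiplied.

\begin{lemma}\label{Lcomp}
Let $zk_1\le\eta<t_1<r<1$ and $\mathcal U=\{t:|t|\le r,\ \mathrm{dist}(t,[0,1])\le\eta\}$. Suppose that $\hat A$ is holomorphic near $\mathcal U$, with $|\hat A(t)|\le e^{B_0|t|}$ on $\mathcal U$ and $B_0\ge0$. Let $\varphi\in\B_r$ and $B=B_0+[\varphi]\le1/(2z)$. Then
\[
[A^\varphi-A_0]\le Kz+e^B\,k_1!\Big(\frac z{r-t_1}\Big)^{k_1}e^{-t_1/z}.
\]
\end{lemma}
\begin{proof}
We may assume $A_0=0$. By (\ref{TL}), $[A^\varphi]\le\sum_i[\varphi]^i[D^iA]/i!$. If the disc of radius $\rho$ about $t\ge0$ lies in $\mathcal U$, Cauchy's estimate gives
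\[
\sum_i\frac{[\varphi]^i}{i!}\,\big|(t^i\hat A)^{(j)}(t)\big|\le j!\,\rho^{-j}e^{B(t+\rho)} .
\]
For $t=0$ and $j<k_1$ take $\rho=jz$. The finite sum in the norm is then at most $z\sum_jj!\,j^{-j}e^{j/2}\le Kz$.

In the integral take $\rho=\min(zk_1,r-t)$. The part where $\rho=zk_1$ is at most $2z\,k_1!\,k_1^{-k_1}e^{k_1/2}\le Kz$. On the remaining part $(r-t)^{-k_1}e^{-t/z}$ is increasing, and its value at $t_1$ gives the second term.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\begin{proof}
Suppose that $\hat F$ is holomorphic within distance $2\eta$ of $[0,1]$, where $0<\eta<1/200$.

\medskip\noindent\emph{(A) Choice of parameters.}
Put $\varrho=\eta e^{-2-1/\eta}$ and $t_1=1-\varrho$. Let $\omega>0$ be small, depending only on $n$. For a large integer $k_0$ put
\[
d=\lfloor\omega\varrho k_0\rfloor,\qquad k=k_0+d,\qquad L=d/\beta,\qquad k_1=\lfloor\varrho k\rfloor .
\]
Then $\omega\varrho k/2\le L\le\omega k_1$. We can therefore fix $r<1$, independently of $k_0$, so that $(\varrho/(r-t_1))^{k_1}\le e^{L/100}$. By Proposition \ref{Plow} we can fix $\alpha_0$ so that
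\begin{equation}\label{ak}
a_{k_0}\ge k_0!\,e^{-L/100}
\end{equation}
for infinitely many $k_0$. We let $k_0\to\infty$ through these values. The results of section \ref{S4} will be used with a radius $r'\in(r,1)$.

The function $\mathcal Q(z)=k_1!(z/\varrho)^{k_1}e^{-t_1/z}$ increases from $0$, and $\mathcal Q(\eta/k_1)\ge1$. Define $z_*\le\eta/k_1$ by
\[
\mathcal Q(z_*)=e^{-(\beta-1/32)L}.
\]
For $z\le z_*$ we have $L[\kappa]=Lz\le\omega$, and Lemma \ref{Lcomp} gives
\begin{equation}\label{comp}
[A^\varphi-A_0]\le Kz+\exp\Big(B-\beta L+\frac L{32}+\frac L{100}\Big).
\end{equation}

\medskip\noindent\emph{(B) The lower bound.}
Take $L'=L$. In Lemma \ref{Llow}, $I\ge d\,(1-o(1))$. We also have $k_0!\binom{k_0}d\ge k!\,(1-2d/k)^d/d!$. By (\ref{ak}) and Stirling's formula, the coefficient of $\kappa^k$ in $v_4$ is at least $k!\exp((\beta-\frac1{100}-K\omega)L)$. For large $k$,
\[
k!\,[\kappa^k]\ge k!\,z^{k_1}e^{-t_1/z}\frac{t_1^{k-k_1}}{(k-k_1)!}
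=\mathcal Q(z)\binom k{k_1}\varrho^{k_1}(1-\varrho)^{k-k_1}\ge\frac{\mathcal Q(z)}k .
\]
All coefficients of $v_4$ are nonnegative, so
\begin{equation}\label{big}
[v_4]_{z_*}\ge\frac1k\exp\Big[\Big(\frac1{32}-\frac1{100}-K\omega\Big)L\Big]\longrightarrow\infty .
\end{equation}
We will contradict this by showing that $[v_4]_{z_*}\le2z_*$.

\medskip\noindent\emph{(C) The norms are finite.}
The inequality (\ref{imp}) is monotone in $L$, so it also holds for $\bar X$. By Lemmas \ref{Limp} and \ref{Lbd} and by (\ref{skel}), the series $b$ and $m^{j-4}\Gamma_{j,\infty}(0)$, $4\le j\le n$, have a common majorant $Y_*(\lambda)\in\B_{r'}$. It is independent of $L'$, and $Y_*(0)=0$.

Put $\varsigma=h+\bar\varpi$ and $\Lambda=\kappa(1-\varsigma)^{-2}$. By (\ref{dict}) and (\ref{h}),
\[
|\lambda|\preceq\Lambda,\qquad\varsigma\preceq\frac{3(1+\varsigma)}{1-2\varsigma}\,Y_*(\Lambda),\qquad\Lambda\preceq\kappa+2\varsigma\Lambda .
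\]
The second inequality bounds $\varsigma$ by a convergent power series in $Y_*(\Lambda)$ without constant term. The last assertion of Lemma \ref{Limp} then applies to $\Lambda$. Hence $h$, $\bar\varpi$ and the $\bar v_j$ belong to $\B_{r'}$.

\medskip\noindent\emph{(D) The continuity argument.}
Put $w_4=(v_4-\kappa)/\kappa^2$, and $w_j=v_j/\kappa^{j/2}$ for $6\le j\le n$. These series have nonnegative coefficients. We claim that, for all $z\le z_*$,
\begin{equation}\label{boot}
[\bar w_4]\le2L,\qquad[\bar\varpi/\kappa]\le\sqrt\omega\,L,\qquad\sup_{L'}\,[w_j]\le1/\sqrt\omega\quad(6\le j\le n).
\end{equation}
By (C) and (\ref{cont}), the left sides are continuous in $z$ and tend to the constant terms as $z\to0$. The constant term of $w_4$ lies in $[\beta L'-K,\beta L']$ by (\ref{oneloop}). That of $\varpi/\kappa$ is zero, and those of the other $w_j$ are at most $K$. So (\ref{boot}) holds for small $z$. It suffices to assume (\ref{boot}) at some $z\le z_*$ and to derive it with strict inequalities.

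From (\ref{boot}) and (\ref{h}) we get
\[
[v_4/\kappa-1],\ [\Theta-1],\ [Z^{\pm1}-1],\ [\Xi-1]\le K\omega,\qquad[\varphi_0]\le K\sqrt\omega\,L,
\]
where $\varphi_0=(Z^2-1)/\kappa=1/\lambda-1/\kappa$. Lemma \ref{Lmass} gives $[\bar\varpi/\kappa]\le Lz[\Theta][\bar w_4]\le K\omega L$. This improves the second bound in (\ref{boot}).

\emph{Initial values.} At $L'=L/2$ the parameter $\sigma$ of the norm $\|\cdot\|$ equals $25L/32$. We combine (\ref{point}) with (\ref{comp}), where $B\le(25/32+K\sqrt\omega)L$. For any series $A$ in $\lambda$, re-expanded in $\kappa$, this gives
\[
[A(\lambda)]\le\|A\|\big(1+e\sigma(Kz+e^{-L/2})\big)\le2\|A\| .
\]
By (\ref{run}) and (\ref{dict}), at $L'=L/2$ we therefore have $[w_j]\le K$ for $j\ge6$, and
\[
[w_4]=\Big[Z^{-2}\frac{\beta L'-\varphi}{1-\lambda(\beta L'-\varphi)}\Big]\le(1+K\omega)\,\frac{\beta L}2+K .
\]
So the nonconstant part of $w_4$ has norm at most $K\omega L$ at $L'=L/2$.

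\emph{The four-point function.} By (\ref{hier}),
\[
|\partial_{L'}w_4|\preceq K\,\Xi\,\big(L\kappa w_6+(1+\kappa\bar w_4)^2\big).
\]
The nonconstant part of the right side has norm at most $K\sqrt\omega$. We integrate it over $[L/2,L]$, and treat the constant term of $w_4$ by (\ref{oneloop}). The result is
\begin{equation}\label{w4}
[\bar w_4]\le(\beta+K\sqrt\omega)L .
\end{equation}
This improves the first bound in (\ref{boot}).

\emph{The $n$-point function.} This is the only place where the assumption on $\hat F$ is used. Since $u=v_4/Z^2$, (\ref{w4}) gives
\[
\varphi_1=\frac1u-\frac1\kappa=\frac{\varphi_0-w_4}{1+\kappa w_4},\qquad[\varphi_1]\le(\beta+K\sqrt\omega)L .
\]
Let $\tilde F=F/u^{n/2}$ and $\tilde F_{L'}=F_{L'}/u^{n/2}$. Their Borel transforms are derivatives of $\hat F$ and $\hat F_{L'}$.

Our assumption allows Cauchy discs of radius $\eta$ about every point of $[0,1]$. For $A=\tilde F$ we may therefore take $\rho=zk_1$ throughout the integral in the proof of Lemma \ref{Lcomp}, and the second term of that lemma is absent. Hence
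\[
[\tilde F(u)]\le|\tilde F(0)|+K_Fz\le K
\]
for large $k_0$, where $K_F$ depends only on $F$ and $\eta$.

The set $\mathcal U$ is a compact subset of $\mathcal D$. By Theorem \ref{T1} and Cauchy's estimate, the constant term of $\tilde F_{L'}-\tilde F$, and its Borel transform on $\mathcal U$, are bounded by $K_re^{-L/16}$. Here $K_r$ does not depend on $k_0$. By (\ref{comp}),
\[
[\tilde F_{L'}(u)-\tilde F(u)]\le K_re^{-L/16}\Big(2+e^{(1/32+1/100+K\sqrt\omega)L}\Big)\le1 .
\]
Thus $[\tilde F_{L'}(u)]\le K$.

In units where $m=1$, (\ref{dict}) shows that $Z^{n-2}\G(0)^{n/2-2}O$ is a sum of trees with vertices $v_j$ and lines $\G(0)$. All its terms are $\succeq0$, and one of them is $v_n$. Hence
\[
w_n\preceq Z^{n-2}\G(0)^{n/2-2}(u/\kappa)^{n/2}\tilde F_{L'}(u),\qquad\text{so that}\quad[w_n]\le K .
\]

\emph{The intermediate functions.} Let $6\le j\le n-2$, and divide (\ref{hier}) by $\kappa^{j/2}$. The first term becomes $L\kappa w_{j+2}$, of norm at most $\sqrt\omega$. Each factor of a product becomes $v_4/\kappa$ or $\kappa w_{j'}$ with $j'\ge6$, of norm at most $2$. Since $j/2-2\ge1$, integration from $L/2$ gives $[w_j]\le K$.

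The last two estimates improve the third bound in (\ref{boot}). So (\ref{boot}) holds at $z_*$, and $[v_4]_{z_*}\le z_*(1+2\omega)$. This contradicts (\ref{big}).
\end{proof}

A different renormalization scheme is obtained by substituting formal series in a new coupling $g'=g+\mathcal O(g^2)$ for the coupling, the mass and the normalization of the field. Let $P_2(p^2)$ be its inverse propagator, and let $P_j$, $j\ge4$, be its 1PI functions at zero momentum.

\begin{corollary}
In every scheme, and for every even $n\ge6$, at least one of the series $P_2(0)$, $P_2'(0)$, $P_4$, $P_n$ has a Borel transform which does not extend holomorphically to a neighbourhood of $[-16\pi^2,0]$.
\end{corollary}
\begin{proof}
We have $g=P_4/P_2'(0)^2$, and the 1PI version of $F$ is a constant multiple of $P_nP_2(0)^{n/2-2}P_2'(0)^{2-n}$. Suppose that all four transforms are holomorphic near the segment. By section \ref{S23} the same holds for these two series in $g'$. By the second formula in (\ref{TL}) it then holds for $F$ as a series in $g$, contrary to Theorem \ref{T2}.
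\end{proof}

\section*{Concluding remarks}

We have located the first singularity on the negative Borel axis for the zero-momentum Schwinger functions of massive $\phi^4_4$ theory with six or more arguments. No expansion around the instanton was needed. Its action entered only through the Sobolev constant, and the counterterms were controlled through positivity and the flow in the mass.

The argument does not determine the type of the singularity. It does not cover the two- and four-point functions at nonzero momentum, at which the hierarchy (\ref{hier}) does not close. It also says nothing about the existence of the renormalon at $32\pi^2/3$, which lies on the side of the Borel plane where we have no positivity. For the massless theory a different statement is to be expected, since infrared renormalons should appear on the negative axis before the instanton point.

\end{document}
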